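# Order-dominant pairs beyond the square barrier

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\alpha,\beta,\gamma_1,\dots,\gamma_k$ denote rationals other than $0,\pm1$. The pair $(\alpha,\beta)$ is *order-dominant* if $\operatorname{ord}_p\alpha>\operatorname{ord}_p\beta$ for infinitely many primes $p$. Under GRH this holds exactly when $\alpha$ is not a power of $\beta$ ([J]; see [JP]).

**Previous results without GRH.**

- Just and Pollack [JP] treat several explicit families. They show that $(A,2)$ is order-dominant for all but $O(x/(\log x)^{1-\varepsilon})$ positive integers $A\le x$.
- Konyagin and Pollack [KP] call a pair *special* if, for infinitely many $p$, $\alpha$ is a nonresidue and $\beta\in\langle\alpha^2\rangle$ modulo $p$. They show that all but $O(x^{3/2}\log x)$ integer pairs up to $x$ are special, with $O(x^{1/2}\log x)$ exceptions for fixed $\beta$. They predict that a pair is special whenever $\alpha$ is not a square and $\mathbb Q(\sqrt\alpha)\ne\mathbb Q(\sqrt\beta)$. A square $\alpha$ is never special, so their method cannot improve these exponents.
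- Schinzel and Wójcik [SW] show that any two such rationals have equal orders infinitely often.
- In 2026, OpenAI [O] obtained the infinitude in Artin's primitive root conjecture and results on smooth shifted primes. Their zero-free half-plane was then extended as follows.

**Theorem Z** ([L, Main theorem]). *No finite-order Hecke $L$-function of any number field vanishes in $\operatorname{Re}s>31/32$.*

Liu credits this form to Cureton and Thorner, and improves the constant to below $7/8$. Theorem Z comes from recent preprints and I use it as a black box. All the results below depend on it. Every other input is classical or published.

**New results.** "A positive proportion" means positive lower density among the primes.

**Theorem 1.** *Suppose that one of the following holds:*

*(a) $\alpha\notin\langle\beta\rangle\mathbb Q^{\times2}$;*

*(b) $\alpha\notin\langle\beta\rangle\mathbb Q^{\times3}$;*

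*(c) neither $\alpha$ nor $9$ lies in $\langle\beta,-4\rangle\mathbb Q^{\times4}$.*

*Then $\operatorname{ord}_p\alpha>\operatorname{ord}_p\beta$ for a positive proportion of primes. In case (a) the pair is special, as Konyagin and Pollack predicted.*

Every pair covered by [JP, Theorems 1–3] or by [KP] satisfies (a) or (b). Theorem 1 also covers pairs with $\alpha$ a square, such as $(9,2)$, $(4,5)$ and $(64,5)$.

**Corollary 2.** *All but $O(x^{13/12})$ integer pairs with $1<|A|,|B|\le x$ are order-dominant. The pair $(A,2)$ is order-dominant whenever $A$ is not of the form $2^jc^{12}$, which leaves $O(x^{1/12})$ values of $A$.*

**Theorem 3.** *Suppose no product of the $\gamma_i$ lies in $-\mathbb Q^{\times2}$; for example, all $\gamma_i$ are positive. Then $\operatorname{ord}_p\gamma_1=\dots=\operatorname{ord}_p\gamma_k$ for a positive proportion of primes.*

These follow from an Artin-type theorem that allows non-abelian Frobenius conditions.

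**Theorem 4.** *Let $F/\mathbb Q$ be finite Galois and abelian over an imaginary quadratic subfield. Suppose its maximal abelian subfield is $\mathbb Q(\zeta_N)$, with $N$ even, and let $\sigma\in\operatorname{Gal}(F/\mathbb Q)$. For a positive proportion of primes $p$, the Frobenius class is that of $\sigma$, and every prime factor of every index $(p-1)/\operatorname{ord}_p\gamma_i$ divides $N$.*

I do not obtain the full GRH classification. For example, $(2^{12},3)$ is not covered.

**Credit for ideas.** Removing index divisors through Kummer fields is Hooley's method. Combining it with a zero-free strip and a controlled factorization of $p-1$ comes from [O]. So does the outline of §6: pass to a determinant equation, enlarge its graph by products of small primes, and compare with major arcs. I cite [O] from memory and use no statement from it. Its methods may well give the infinitude in those cases above that need only congruence conditions. Here the graph is estimated by a shear and a random submatrix argument, in the style of Bourgain–Tzafriri and Tropp.

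## 2. Tools

Write $e(t)=e^{2\pi it}$, and let $\tau$ be the divisor function. Let $\rho$ be the trivial representation or an irreducible two-dimensional representation of $\operatorname{Gal}(F/\mathbb Q)$. Let $\lambda,\mu_\rho,\Lambda_\rho$ be the Dirichlet coefficients of $L(s,\rho)$, $1/L(s,\rho)$ and $-L'/L(s,\rho)$. Then $|\lambda|,|\mu_\rho|\le\tau$. In dimension two, $L(s,\rho)$ is a Hecke $L$-function of the quadratic subfield, and $\sum\lambda(n)e(nz)$ is a cusp form of weight one (Hecke).

Standard contour integration gives three consequences of Theorem Z. For $\chi$ modulo $d$, real $t$, and any number field $E$,

$$\sum_{p\le Y}\chi(p)p^{it}\log p=1_{\chi=\chi_0}\frac{Y^{1+it}}{1+it}+O\big(Y^{0.99}\log^2(d(|t|+2))\big),\tag{1}$$

$$\sum_{n\le Y}\mu_\rho(n)\chi(n)\ll_\rho dY^{0.99},\tag{2}$$

$$\sum_{\mathrm N\mathfrak p\le Y}\log \mathrm N\mathfrak p\ll Y+Y^{0.99}\big([E:\mathbb Q]+\log|\operatorname{disc}E|\big).\tag{3}$$

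We also use the following results.

**Shiu [S].** If $g$ is multiplicative, $0\le g\le\tau^{O(1)}$, $(a,r)=1$ and $r\le\sqrt Y$, then
$$\sum_{n\le Y,\ n\equiv a\ (r)}g(n)\ll\frac{Y}{\varphi(r)\log Y}\exp\sum_{p\le Y}\frac{g(p)}p.$$

**Harcos [H, Theorem 1].** Let $\dim\rho=2$ and fix $W\in C_c^\infty(0,\infty)$. For positive integers $a,b$, an integer $h\ne0$, and $Y_1\asymp Y_2\ge ab$,
$$\sum_{am-bn=h}\lambda(m)\overline{\lambda(n)}\,W(am/Y_1)W(bn/Y_2)\ll Y_1^{9/10+\varepsilon}.$$
Harcos assumes $(a,b)=1$. In general, divide the equation by $(a,b)$.

**Matrix Chernoff [T, Theorem 1.1].** Let $Y_i$ be independent positive semidefinite $n\times n$ matrices with $\|Y_i\|\le b$ and $\|\sum\mathbb EY_i\|\le m$. Then $\|\sum Y_i\|\le6m+tb$ with probability at least $1-n2^{-t}$.

**Vinogradov's bilinear bound.** If $(j,d)=1$ and $|\theta-j/d|\le d^{-2}$, the matrix $(e(\theta mn))_{|m|\le Y_1,|n|\le Y_2}$ has squared norm $\ll(Y_1Y_2/d+Y_1+Y_2+d)\log2d$.

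## 3. Deductions from Theorem 4

Let $F_0/\mathbb Q$ be finite Galois and abelian over an imaginary quadratic subfield. Suppose its maximal abelian subfield $F_0^{\rm ab}$ lies in a compositum of $\mathbb Q(\zeta_9)$ and quadratic fields. We claim:

$(*)$ *Each Frobenius class of $F_0$ contains a positive proportion of primes for which the indices of the $\gamma_i$ have no prime factor $\ell\ge5$.*

Choose $N$ divisible by $72$ with $F_0^{\rm ab}\subset\mathbb Q(\zeta_N)$. Then $F=F_0(\zeta_N)$ has maximal abelian subfield $\mathbb Q(\zeta_N)$. Given $\sigma\in\operatorname{Gal}(F_0/\mathbb Q)$, choose $a\in(\mathbb Z/N)^\times$ agreeing with it on $F_0^{\rm ab}$.

If $\ell\ge5$ divides both $N$ and $a-1$, multiply the $\ell$-component of $a$ by $4$. This does not change the action on $F_0^{\rm ab}$. Now $\sigma$ and $a$ define an automorphism of $F$. The primes that Theorem 4 supplies for it have $\ell\nmid p-1$ for all $\ell\ge5$ dividing $N$. This proves $(*)$.

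**Theorems 1(a) and 3.** Take $F_0=\mathbb Q(i,\zeta_9,\sqrt{\gamma_j},\sqrt[3]{\gamma_j}:j\le k)$. The field $\mathbb Q(\zeta_3,\sqrt[3]{\gamma_j}:j\le k)$ has maximal abelian subfield $\mathbb Q(\zeta_3)$. Hence any automorphism of $\mathbb Q(i,\sqrt{\gamma_j}:j\le k)$ extends to one of $F_0$ that moves $\zeta_9$ and fixes the real cube roots. For the resulting primes, $9\nmid p-1$ and each $\gamma_j$ is a cube, so its order is prime to $3$. By $(*)$, the odd parts of all the orders agree.

For Theorem 3, move $i$ and fix every $\sqrt{\gamma_j}$. All the orders are then odd, hence equal.

For Theorem 1(a), take $(\gamma_1,\gamma_2)=(\alpha,\beta)$, move $\sqrt\alpha$ and fix $\sqrt\beta$. Then $\alpha$ is a nonresidue and $\operatorname{ord}_p\alpha/\operatorname{ord}_p\beta$ is an even integer.

**Theorem 1(b).** Take $F_0=\mathbb Q(\zeta_{12},\sqrt[3]\alpha,\sqrt[3]\beta)$. By Kummer theory, some $\sigma$ fixes $\zeta_3$ and $\sqrt[3]\beta$ and moves $i$ and $\sqrt[3]\alpha$. Then $p\equiv7\pmod{12}$, and $\beta$ is a cube while $\alpha$ is not. By $(*)$, the ratio of the orders is at least $3/2$.

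**Theorem 1(c).** Take $F_0=\mathbb Q(i,\sqrt3,\sqrt[4]\alpha,\sqrt[4]\beta)$. Complex conjugation acts by inversion on the abelian group $\operatorname{Gal}(F_0/\mathbb Q(i))$, so $F_0^{\rm ab}$ is multiquadratic.

We have $\mathbb Q^\times\cap\mathbb Q(i)^{\times4}=\langle-4\rangle\mathbb Q^{\times4}$. So the stabilizers of $\sqrt[4]\alpha$ and $\sqrt3$ in $\operatorname{Gal}(F_0/\mathbb Q(i,\sqrt[4]\beta))$ are proper subgroups. Choose $\sigma$ outside both. Then $p\equiv5\pmod{12}$, and $\beta$ is a fourth power while $\alpha$ is not. By $(*)$, the ratio is at least $2$.

**Corollary 2.** A class modulo $\mathbb Q^{\times m}$ contains $O(x^{1/m})$ integers in $[-x,x]$. If $9\notin\langle B,-4\rangle\mathbb Q^{\times4}$, the failure of (b) and (c) confines $A$ to $O(1)$ classes modulo twelfth powers.

Otherwise every prime $\ell\ge5$ divides $B$ to an even power. There are $O(x^{1/2})$ such $B$, and (a) and (b) leave $O(x^{1/6})$ values of $A$ for each.

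For $B=2$, the failure of all three conditions makes $A$ positive, with odd part a twelfth power. ∎

## 4. Proof of Theorem 4

Let $x$ be large, $L=\log x$ and $z=\exp(L^{19/20})$. An integer is *rough* if it has no prime factor $\le z$. Write $g^\flat$ for the restriction of $g$ to rough integers, and $g^\sharp$ for its restriction to $z$-smooth integers.

Let $\Pi$ be the product of the primes $\equiv1\pmod N$ in $(L^{1/8},L^{1/4}]$, so $\log\Pi\ll L^{1/4}$. For powers of two $Q,S$ with $L^{1/4}\le\log Q\le2L^{1/4}$, define:

- $\mathcal Q$, the set of primes $q\equiv1\pmod N$ in $(Q,2Q]$;
- $\mathcal S$, the set of divisors $s$ of $\Pi$ in $(S,2S]$ with exactly $2000$ prime factors;
- $\mathcal R=\{qs:q\in\mathcal Q,\ s\in\mathcal S\}$ and $H=x/(QS)$.

Call a nonempty $\mathcal R$ a *block*. For a block, $L^{250}\ll S\le L^{500}$. There are $O(L^{1/3})$ blocks, and Mertens' theorem in progressions gives
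$$\sum_{\text{blocks}}H|\mathcal R|\asymp x.\tag{4}$$
If $r\in\mathcal R$ and $H<h\le2H$, then $x<rh+1\le9x$. Each integer has at most $L^{O(1)}$ such representations.

**Proposition 5.** *Let $\mathcal H$ be any set of integers $h\in(H,2H]$ with $(h+1,N)=1$. Put*
$$\Sigma_\rho=\sum_{h\in\mathcal H}\sum_{r\in\mathcal R}\Lambda_\rho^\flat(rh+1),\qquad\mathcal E=H|\mathcal R|L^{-1/10}+x/L.$$
*Then $\Sigma_1\ge|\mathcal H||\mathcal R|-O(\mathcal E)$, and $\Sigma_\rho\ll\mathcal E$ if $\dim\rho=2$.*

Assume this for now. Let $\sigma\zeta_N=\zeta_N^a$, and let $w$ be a large constant. Implied constants in this section do not depend on $w$, although the threshold for $x$ does.

Let $\mathcal H$ consist of the $h\equiv a-1\pmod N$ in $(H,2H]$ whose prime factors either divide $N$ or lie in $(w,x^{1/200}]$. The $x^{1/200}$-smooth integers in $(H,2H]$ have the same positive Dickman density in every class to a fixed modulus. Hence $|\mathcal H|\gg H/\log w$.

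The group $G=\operatorname{Gal}(F/\mathbb Q)$ has an abelian subgroup of index two, so its irreducible representations have dimension at most two. Let $\mathcal C$ be the class of $\sigma$. For $p\equiv a\pmod N$,
$$1_{\operatorname{Frob}_p\in\mathcal C}=\frac{|\mathcal C|}{|G|}\Big(\varphi(N)+\sum_{\dim\rho=2}\overline{\operatorname{tr}\rho(\sigma)}\,\operatorname{tr}\rho(\operatorname{Frob}_p)\Big).$$

Let $\nu(p)$ count the representations $p=rh+1$ with $h\in\mathcal H$, over all blocks. Proper prime powers are negligible, and the errors $\mathcal E$ sum to $o(x)$. So Proposition 5 and (4) give
$$\sum_{\operatorname{Frob}_p\in\mathcal C}\nu(p)\gg\frac{x}{L\log w}.$$
The numbers $r$ are squarefree, and the primes available to them have bounded reciprocal sum. Brun–Titchmarsh therefore gives
$$\sum_p\nu(p)^2\ll\frac xL\sum_{r,r'}\frac1{\varphi([r,r'])}\ll\frac xL.$$
By Cauchy–Schwarz, $\gg x/(L\log^2w)$ primes in $(x,9x]$ have Frobenius class $\mathcal C$ and $\nu(p)>0$.

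Suppose that for such a $p$, a prime $\ell\nmid N$ divides the index of $\gamma_i$. Then $w<\ell\le x^{1/200}$, and $p$ splits completely in $\mathbb Q(\zeta_\ell,\gamma_i^{1/\ell})$. For large $w$ this field has degree $\ell(\ell-1)$ and log-discriminant $O(\ell^2\log\ell)$. By (3), the number of these $p$ is
$$\ll\sum_{w<\ell\le x^{1/200}}\Big(\frac{x}{\ell^2L}+x^{0.99}\Big)\ll\frac{x}{wL}+x^{0.995}.$$
Taking $w$ large proves Theorem 4. ∎

## 5. Proof of Proposition 5

Put $U=x^{1/100}$.

**Lemma 6 (Type I).** *Let $c_D$ be supported on $D\le U^2$, with $|c_D|\le L\tau(D)$. Let $\omega_r$ be either $1$ or $\log r$. Then*
$$\sum_{h\in\mathcal H}\Big|\sum_{r\in\mathcal R}\omega_r\Big((c*\lambda)(rh+1)-1_{\rho=1}\sum_{(D,Nrh)=1}\frac{c_D}{\varphi(D)}\Big)\Big|\ll\frac x{L^2}.$$

*Proof.* Fix $s$. By Cauchy–Schwarz, it suffices to show that the inner sum over $q$ has square sum $\ll HQ^{1.98}L^{O(1)}$ over $h$.

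Suppose $\rho=1$. Since $(rh+1,N)=1$, only $D$ prime to $N$ occur. The inner sum is
$$\sum_{(D,N)=1}\frac{c_D}{\varphi(D)}\sum_{\chi\ne\chi_0\ (D)}\chi(-sh)\sum_{q\in\mathcal Q}\omega_{qs}\chi(q).$$
By (1), the sum over $q$ is $\ll Q^{0.99}L^3$.

Square and sum over all $h\in(H,2H]$. The sum of $\chi(h)\overline{\chi'(h)}$ is $O(DD')$ unless $\chi,\chi'$ come from the same primitive character. That happens for at most $(D,D')$ pairs. The total is
$$\ll Q^{1.98}L^{8}\sum_{D,D'\le U^2}\tau(D)\tau(D')\Big(\frac{H\,(D,D')}{\varphi(D)\varphi(D')}+DD'\Big)\ll HQ^{1.98}L^{O(1)}.$$

Suppose $\dim\rho=2$. Insert a smooth weight $W((rh+1)/x)$ with $W=1$ on $[1,9]$. By positivity, let $sh$ range over all positive integers, and expand the square. By Shiu, the terms $q=q'$ give $xL^{O(1)}=HQL^{O(1)}$.

For $q\ne q'$ and fixed $D,D'$, we are summing $\lambda(m)\overline{\lambda(m')}W(Dm/x)W(D'm'/x)$ over all solutions of
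$$q'Dm-qD'm'=q'-q.$$
By Harcos this is $\ll(Qx)^{9/10+\varepsilon}$. Summing over $q,q',D,D'$ gives $O(x^{0.95})$. ∎

**Proposition 7 (Type II).** *Let $AB\asymp x$, $B\ge z/2$ and $A\ge B\exp(L^{2/3})$. Let $\xi,\eta\ll L\tau$ be supported on rough integers in $(A,2A]$ and $(B,2B]$ respectively, and put $f=\xi*\eta$. Suppose that for every fixed $J$,*
$$\sum_nf(n)\chi(n)n^{it}\ll_JxL^{-J}\quad\text{whenever }|t|\le L^J\text{ and }\chi\text{ has modulus}\le L^J.\tag{5}$$
*Then*
$$\sum_{h\ge1}\Big|\sum_{r\in\mathcal R}f(rh+1)\Big|^2\ll xQS^{7/8}L^{20}.$$

This is proved in §6. By Cauchy–Schwarz it gives
$$\sum_{h\in\mathcal H}\Big|\sum_rf(rh+1)\Big|\ll xS^{-1/16}L^{10}\ll x/L^2.\tag{6}$$

The Euler product gives Rankin's bound
$$\sum_k\tau^\sharp(k)k^{-1+1/\log z}\ll L^{O(1)}.\tag{7}$$
Since $\mu_\rho^\flat=\mu_\rho*\lambda^\sharp$, (2) and (7) imply, for $\chi$ modulo $m$,
$$\sum_{d\le Y}\mu_\rho^\flat(d)\chi(d)\ll mL^{O(1)}Y^{1-1/\log z}.\tag{8}$$
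Note that $U^{-1/\log z}$ is smaller than every fixed power of $1/L$. Now write
$$\Lambda_\rho^\flat(n)=\sum_{dm=n}\mu_\rho^\flat(d)\lambda^\flat(m)\log m.$$

**Terms with $d>U$.** Every nonzero term has $m>z$. Split $(d,m)$ into $O(L)$ dyadic boxes with $dm\asymp x$.

If the ratio of the longer side to the shorter is at least $\exp(L^{2/3})$, then (6) applies. Indeed, (5) follows from (8) by partial summation. These boxes give $O(x/L)$ in total.

There are $O(L^{2/3})$ other boxes. Apply Shiu to $\tau^\flat$ in each variable. For each $r$, each such box contributes $\ll L\cdot(x/r)(L^{-9/10})^2$. Their total is $\ll H|\mathcal R|L^{-2/15}$.

**Terms with $d\le U$.** Since $\lambda^\flat=\mu_\rho^\sharp*\lambda$, these equal
$$\sum_{dkm=n,\ d\le U}\mu_\rho^\flat(d)\mu_\rho^\sharp(k)\lambda(m)\log(n/d).$$
By (7), the terms $k>U$ contribute $\ll xL^{O(1)}U^{-1/\log z}$ to $\Sigma_\rho$.

For the rest, write $\log(n/d)=\log r+\log h-\log d+O(1/x)$ and apply Lemma 6 three times, with $D=dk$. The error is $O(x/L)$. This finishes the case $\dim\rho=2$.

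For $\rho=1$, each pair $(r,h)$ leaves the main term
$$\Big(\sum_{d\le U,\ (d,h)=1}\frac{\mu^\flat(d)\log(rh/d)}{\varphi(d)}\Big)\Big(\sum_{k\le U,\ (k,Nrh)=1}\frac{\mu^\sharp(k)}{\varphi(k)}\Big).$$
By (7), the second factor is $\prod_{p\le z,\ p\nmid Nrh}(1-\frac1{p-1})+O(L^{-10})$.

In the first factor, dropping $(d,h)=1$ and replacing $\varphi(d)$ by $d$ costs $L^{O(1)}/z$. By (8), the sum may then be extended to infinity. The series
$$\sum_d\mu^\flat(d)d^{-s}=\zeta(s)^{-1}\prod_{p\le z}(1-p^{-s})^{-1}$$
vanishes at $s=1$, with derivative $\prod_{p\le z}(1-1/p)^{-1}$. The first factor equals this derivative up to $O(L^{-10})$.

As $N$ is even, the main term is at least
$$2\prod_{p>2}\big(1-(p-1)^{-2}\big)-o(1)>1.\qquad∎$$

## 6. Proof of Proposition 7

A rough integer of size $O(x)$ has $O(L^{1/20})$ prime factors. So $L$, $S$ and the maxima of $|\xi|,|\eta|,|f|$ are all at most $Q^{o(1)}$. Also $z$, $B$ and $A/B$ exceed every fixed power of $Q$.

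### 6.1. A determinant equation

Expand the square. Since $f\ll L^2(\tau*\tau)$, Cauchy–Schwarz and Shiu bound the contribution of each pair $(r,r')$ by $O(HL^{19})$. There are $O(Q^2S^{15/8})$ pairs with $q=q'$ or $(s,s')>S^{1/8}$, and their contribution is acceptable.

For the others, fix $g=(s,s')\le S^{1/8}$ and rename $s,s'$ as $gs,gs'$. Put $T=S/g$. The new pairs $(s,s')$ form a symmetric set $\mathcal T\subset(T,2T]^2$ of coprime pairs. Each has $ss'\mid\Pi$, and $\tau(ss')$ is bounded and constant on $\mathcal T$.

There is an $h$ with $n=gq's'h+1$ and $n'=gqsh+1$ exactly when
$$qs(n-1)=q's'(n'-1),\qquad n'\equiv1\pmod g.$$
Write $n=ab'$ and $n'=a'b$. Fix the class of $a'$ modulo $g$, which also fixes that of $b$. Put
$$\Phi(a,b)=\xi_a\overline{\eta_b},\qquad\Phi'(a',b')=\xi_{a'}\overline{\eta_{b'}},$$
with $b$ and $a'$ restricted to these classes.

There are at most $S^{1/4}$ choices of $g$ and the class. So, with $\delta=qsab'-q's'a'b$, it suffices to prove
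$$\mathcal B:=\sum_{(s,s')\in\mathcal T}\ \sum_{q\ne q'}\ \sum_{a,b,a',b'}\Phi(a,b)\overline{\Phi'(a',b')}\,1_{\delta=qs-q's'}\ll xQT^{1/2}L^{11}.\tag{9}$$

Put $R=QT$ and $M=T^3L$. Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the set of points within $M/Q$ of a fraction with denominator at most $M$. Let $\mathfrak m$ be its complement. Define the real even functions
$$K_{\mathfrak M}(t)=\int_{\mathfrak M}e(\theta t)\,d\theta,\qquad K_{\mathfrak m}(t)=\int_{\mathfrak m}e(\theta t)\,d\theta\qquad(t\in\mathbb Z).$$
Their sum is $1_{t=0}$, and $|K_{\mathfrak M}|\le|\mathfrak M|\le2M^3/Q$.

Fix a smooth even $\psi$ with $1_{[-4,4]}\le\psi\le1_{[-5,5]}$. Then $\mathcal B=\mathcal B_{\mathfrak M}+\mathcal B_{\mathfrak m}$, where $\mathcal B_\bullet$ has
$$\psi(\delta/R)\,K_\bullet(\delta-qs+q's')$$
in place of the indicator.

### 6.2. Major arcs

Fix $(s,s')$ and $\theta=j/d+\vartheta$, with $d\le M$ and $|\vartheta|\le M/Q$. Let $f'$ be the convolution $\xi*\eta$ with the congruence restrictions above. With $\delta=qsn-q's'n'$, we show that for every fixed $J$,
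$$I:=\sum_{q,q',n,n'}f(n)\overline{f'(n')}\,\psi(\delta/R)\,e(\theta(\delta-qs+q's'))\ll xQ^2L^{-J}.\tag{10}$$
The terms $q=q'$ contribute at most $xQ^{1+o(1)}$, because $q$ and $n$ leave $O(1)$ choices of $n'$. So (10) implies $\mathcal B_{\mathfrak M}\ll xQ$.

Put $v=x\log(qsn/(q's'n'))$ and $w=\log(q's'n'/(xR))$. Then $w=O(1)$ and $\delta/R=xe^w(e^{v/x}-1)$. After inserting a fixed cutoff in $w$, the factor $\psi(\delta/R)e(\vartheta\delta)$ is a smooth function of $(v,w)$. It has bounded support, and its derivatives of any fixed order are $L^{O(1)}$. Fourier inversion gives
$$I\ll L^{O(1)}\iint\frac{|C(xt)|\,|C'(xt-t')|}{(1+|t|)^2(1+|t'|)^3}\,dt\,dt',$$
where
$$C(t)=\sum_{q,n}e\big(jqs(n-1)/d\big)e(-\vartheta qs)f(n)(qn)^{it},$$
and $C'$ is defined in the same way from $s',f'$.

Write $\|C\|^2=\int|C(xt)|^2(1+|t|)^{-2}dt$. Since $1+|t-t'/x|\le(1+|t|)(1+|t'|)$, Cauchy–Schwarz gives $I\ll L^{O(1)}\|C\|\,\|C'\|$.

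Both $q$ and $n$ are prime to $d$. Expanding in characters modulo $d$ writes $C$ as a combination of at most $M^2$ products $C_1C_2$, with coefficients at most $1$ in modulus, where
$$C_1(t)=\sum_{q\in\mathcal Q}\chi_1(q)e(-\vartheta qs)q^{it},\qquad C_2(t)=\sum_nf(n)\chi_2(n)n^{it}.$$
By the mean value theorem for Dirichlet polynomials, the integral of $|C_2(xt)|^2$ over any unit interval is $\ll xL^{O(1)}$. The same holds for $f'$, so $\|C'\|^2\ll xQ^2L^{O(1)}$.

For $\|C\|$ use three ranges.

- If $|xt|\le L^J$, then $C_2(xt)\ll xL^{-J}$ by (5). This range has length $2L^J/x$.
- If $L^J<|xt|\le x^2$, then $C_1(xt)\ll QL^{O(1)-J}$ by (1) and partial summation.
- If $|t|>x$, the weight saves a factor $x$.

Thus $\|C\|^2\ll xQ^2L^{O(1)-J}$, with the $O(1)$ independent of $J$. This proves (10).

### 6.3. Good vectors

Call $u=(u_1,u_2)\in\mathbb Z^2$ *good* if $B<u_2\le2B$ and no integer pair $(i,j)\ne(0,0)$ satisfies
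$$|j|\le BQ^{-3/4},\qquad|ju_1-iu_2|\le Q^{1/4}.$$
This depends only on $u_2$ and on $u_1$ modulo $u_2$.

We first discard from $\mathcal B_{\mathfrak m}$ the terms in which $(qa,b)$ is not good. In every nonzero term $q\nmid\delta$, so $0<|\delta|\le5R$. The rough number $(a,b)$ divides $\delta$, so it equals $1$.

Fix $s,s',q,q',\delta,b$. If $(qa,b)$ is not good, then $jqa\equiv t\pmod b$ for some $0<|j|\le BQ^{-3/4}$ and $0<|t|\le Q^{1/4}$. Since $b$ is rough, $t$ and hence $j$ are invertible modulo $b$. So $a$ lies in one of $O(BQ^{-1/2})$ classes modulo $b$.

For each class, the congruence $qsab'\equiv\delta\pmod{q'b}$ determines first $b'$, and then $a$ modulo $q'$. This leaves $O(A/(BQ))$ values of $a$, each of which determines $a'$. Summing over $b$ gives $O(xQ^{-3/2})$ terms.

The absolute values of the kernel sum to at most $Q^{o(1)}$ over $\delta$. So the discarded terms total at most $xQ^{1/2+o(1)}$. By symmetry, we may also assume that $(q'a',b')$ is good.

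For good $u$ and an integer $s\in(T,2T]$, put
$$\Omega(u,s)=\{y\in\mathbb R^2:\ |y_2|\le2B,\ |su_1y_2-u_2y_1|\le40R\}.$$
It has area $\asymp R$. By goodness, $Q^{-4/5}\Omega$ contains no nonzero integer point. This has two consequences.

**(G1)** Let $\Omega'\subset\Omega$ be convex and symmetric about $0$, and let $\Gamma\subset\mathbb Z^2$ be a sublattice. Then
$$|\Omega'\cap\Gamma|\ll\operatorname{area}(\Omega')/[\mathbb Z^2:\Gamma]+Q^{4/5}.$$
The first term applies when the points span the plane, and the second when they are collinear.

**(G2)** In a reduced basis of $\mathbb Z^2$, the integer points of $\Omega$ have coordinates bounded by $Y_1,Y_2$, where $Y_1Y_2\asymp R$ and $Y_i\ll Q^{4/5}$. This follows from Minkowski's second theorem.

### 6.4. The enlarged matrix

A *vertex* is a triple $v=(q,E,u)$ with $q\in\mathcal Q$, $E\mid\Pi$, $u$ good and $q\nmid u_2$. If $q\ne q'$ and $E/E'=s/s'$ with $(s,s')\in\mathcal T$, put
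$$X(v,v')=\psi(\delta/R)K_{\mathfrak m}(\delta-qs+q's'),\qquad\delta=su_1u_2'-s'u_1'u_2.$$
Otherwise put $X(v,v')=0$. The matrix $X$ is real and symmetric.

Call $v$ *active* if $q\mid u_1$. Put $\widetilde\Phi(v)=\Phi(u_1/q,u_2)$ on active vertices and $0$ elsewhere, and define $\widetilde\Phi'$ likewise. Each $(s,s')$ arises from exactly $\tau(\Pi)/\tau(ss')$ pairs $(E,E')$. Hence
$$\mathcal B_{\mathfrak m}\ll\frac{|\langle X\widetilde\Phi,\widetilde\Phi'\rangle|}{\tau(\Pi)}+xQ,\qquad\|\widetilde\Phi\|_2^2,\ \|\widetilde\Phi'\|_2^2\ll\tau(\Pi)\,xQL^{10}.\tag{11}$$

Let $\Theta$ be the shear that replaces $u_1$ by $u_1+\Pi u_2/E$. It permutes the vertices and preserves $X$. Each vertex has a unique class $\ell(v)$ modulo $q$ such that $\Theta^\nu v$ is active exactly when $\nu\equiv\ell(v)\pmod q$.

A *cell* $c=(q,\ell)$ is the set of vertices with given $q$ and $\ell(v)=\ell$. Let $P_c$ be the coordinate projection onto $c$.

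**Lemma 8.** *The absolute row sums of $X$ are at most $Q^2$. For all cells $c,c'$,*
$$\|X\|\ll Q,\qquad\|XP_c\|^2\ll QT,\qquad\|P_cXP_{c'}\|\ll1.$$

*Proof.* **The full norm.** Fix $(s,s')$. The relation between $E$ and $E'$ is a partial bijection, so we may ignore these coordinates. Dropping the condition $q\ne q'$ costs a factor of at most $2$. By Parseval in $q$ and $q'$, the norm of the resulting matrix is at most
$$\sup_{\theta\in\mathfrak m}\big\|\big(\psi(\delta/R)e(\theta\delta)\big)_{u,u'}\big\|.$$

Sort the slopes $su_1/u_2$ and $s'u_1'/u_2'$ into intervals of length $5R/B^2$. Only equal or adjacent intervals interact, so it suffices to bound the submatrix for one such pair. All its vectors $(su_1,u_2)$ and $(s'u_1',u_2')$ lie in one region $\Omega(u^0,s)$. In the basis of (G2), $\delta=\pm(y_1y_2'-y_2y_1')$.

Write $\psi(\delta/R)=\int\widehat\psi(t)e(t\delta/R)\,dt$. The range $|t|>M/2$ contributes $O(R/M)$ to the norm, by the trivial bound $O(R)$.

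For $|t|\le M/2$, Dirichlet's theorem gives a reduced fraction $j/d$ with $d\le2Q/M$ and $|\theta+t/R-j/d|\le M/(2Qd)$. Since $\theta\in\mathfrak m$, we have $d>M$. The matrix $e((\theta+t/R)\delta)$ is a submatrix of a tensor product of two matrices covered by Vinogradov's bound. Its norm is therefore
$$\ll(R/d+Q^{4/5}+d)L\ll RL/M.$$
Summing over $\mathcal T$ gives $\|X\|\ll T^2RL/M=Q$.

**Row sums.** Write $X=X_0-X_1$, using the kernels $1_{t=0}$ and $K_{\mathfrak M}$. We claim the following bounds on absolute sums along a row.

| | whole row | columns in one cell |
|---|---|---|
| $X_0$ | $O(QT)$ | $1$ |
| $X_1$ | $Q^{1+o(1)}$ | $Q^{-1/5+o(1)}$ |

The remaining assertions follow from these by Schur's test: a squared norm is at most the largest row sum times the largest column sum. For the cell bounds, apply a power of $\Theta$ so that the cell is given by a fixed $q'$ and the condition $q'\mid u_1'$.

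The entries of $X_1$ are at most $Q^{-1+o(1)}$, and they vanish unless $(s'u_1',u_2')\in\Omega(u,s)$. For fixed $s,s',q'$, (G1) allows $O(R)$ vectors $u'$, of which $O(Q^{4/5})$ have $q'\mid u_1'$. This gives both bounds for $X_1$.

An entry of $X_0$ is nonzero only if
$$s(u_1u_2'-q)=s'(u_1'u_2-q').\tag{12}$$
Fix $v$ and $(s,s')$. Then $u'$ determines $q'$, and $u_1u_2'\equiv q\pmod{s'}$ determines $u_2'$ modulo $s'$. So two solutions $u'$ differ by $(y_1,s'y_2)$, where
$$|y_2|\le B/T,\qquad|su_1y_2-u_2y_1|\le Q.$$
By (G1) there are $O(Q/T)$ solutions. Summing over $\mathcal T$ gives $O(QT)$.

Finally, suppose $(s,s',u')$ and $(s_*,s_*',u^*)$ both solve (12), with the same $q'$ dividing $u_1'$ and $u_1^*$. Then $u_1u_2'\equiv u_1u_2^*\equiv q\not\equiv0\pmod{q'}$. Hence $u_2'-u_2^*=q'j$ with $|j|\le B/Q$. Multiply the two equations by $s_*$ and $s$ respectively, subtract, and divide by $q'$. This gives
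$$(ss_*j)u_1-iu_2=ss_*'-s_*s',\qquad i=\frac{s_*s'u_1'-ss_*'u_1^*}{q'}\in\mathbb Z.$$
Since $T=Q^{o(1)}$, goodness forces $i=j=0$. Thus $s/s'=s_*/s_*'$. By coprimality the pairs are equal, and then $u'=u^*$. ∎

### 6.5. Choosing cells at random

Put $\kappa=\lceil L^{1/3}\rceil$, so that $\kappa\log Q\ll L^{7/12}$.

**Lemma 9.** *Restrict $X$ to a set of $n$ vertices with $\log n\ll L^{1/4}$. Choose classes $\ell_q$ modulo $q$ independently and uniformly, and put $P=\sum_qP_{(q,\ell_q)}$. Then, for a constant $C_0$,*
$$\mathbb E\|PXP\|^{2\kappa}\le(C_0L\sqrt T)^{2\kappa}.$$

*Proof.* For $I\subset\mathcal Q$ put $P_I=\sum_{q\in I}P_{(q,\ell_q)}$. Since $X$ vanishes when $q=q'$, the matrix $PXP$ is four times the average of $P_IXP_{I^c}$ over all $I$. By convexity it suffices to treat a fixed $I$.

We have $\|\mathbb EP_I\|\le1/Q$. Apply matrix Chernoff with $t=L$ to the sums
$$\sum_{q\in I}XP_{(q,\ell_q)}X\qquad\text{and}\qquad\sum_{q\in I}P_cXP_{(q,\ell_q)}XP_c.$$
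By Lemma 8, outside an event of probability $O(n^22^{-L})$,
$$\|P_IX\|^2\ll LQT,\qquad\|P_IXP_c\|^2\ll T+L\quad\text{for every cell }c.$$

Condition on a choice of $(\ell_q)_{q\in I}$ with these properties. Apply Chernoff again, to $\sum_{q\notin I}P_IXP_{(q,\ell_q)}XP_I$. Outside an event of probability $n2^{-L}$,
$$\|P_IXP_{I^c}\|^2\ll LT+L(T+L)\ll L^2T.$$
On the exceptional events the norm is $O(Q)$, so they contribute $o(1)$ to the moment. ∎

### 6.6. The shear imitates a random choice

Define the *slope* of a vertex to be $Eu_1/u_2$. Put $J_0=\lfloor B^2/(5R)\rfloor$ and $\Delta=\Pi/J_0$. If $X(v,v')\ne0$, the slopes differ by at most $5\Pi R/B^2\le\Delta$.

Let $V_j$ be the set of vertices with slope in $[j\Delta,(j+2)\Delta)$. Let $Z_j$ be the restriction of $X$ to the active vertices of $V_j$. The shear adds $\Pi$ to every slope, so $\Theta V_j=V_{j+J_0}$.

We first bound $|V_j|$. Fix $q$, $E$ and one vertex $(q,E,u^0)\in V_j$. Every other vertex with these $q,E$ has $u_2\le2B$ and $|u_1^0u_2-u_2^0u_1|\ll\Pi R$. In these two coordinates, goodness of $u^0$ allows at most one point in each box of size $BQ^{-3/4}\times Q^{1/4}$. Hence $|V_j|\le n$ for some $n$ with $\log n\ll L^{1/4}$.

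Put $\nu_0=\lceil5QA/B\rceil\ge\exp(L^{2/3})$. The supports of $\widetilde\Phi$ and $\widetilde\Phi'$ have slopes in $(0,4\Pi QA/B]$. Therefore
$$|\langle X\widetilde\Phi,\widetilde\Phi'\rangle|\le3\sum_{0\le j<J_0\nu_0}\|Z_j\|\,\|\widetilde\Phi|_{V_j}\|_2\,\|\widetilde\Phi'|_{V_j}\|_2,\qquad J_0\nu_0\ll x.\tag{13}$$

Fix $0\le j<J_0$. Under $\Theta^\nu$, the matrix $Z_{j+\nu J_0}$ corresponds to $PXP$ on $V_j$, with $\ell_q=\nu\bmod q$ for every $q$.

Expand the trace of its $2\kappa$-th power over closed walks in $V_j$. A walk survives exactly when $\nu\equiv\ell(v)\pmod q$ at each of its vertices. These conditions are either inconsistent, or define one class modulo the product of the distinct primes $q$ involved. So the proportion of $\nu\in[0,\nu_0)$ satisfying them is within $1/\nu_0$ of their probability in Lemma 9.

The total absolute weight of all walks is at most $nQ^{4\kappa}=o(\nu_0)$. It follows that
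$$\frac1{\nu_0}\sum_{0\le\nu<\nu_0}\|Z_{j+\nu J_0}\|^{2\kappa}\le n(C_0L\sqrt T)^{2\kappa}+1.$$

By Markov's inequality, $\|Z_j\|\le2C_0L\sqrt T$ for all but a proportion $O(n4^{-\kappa})\ll\exp(-L^{1/3})$ of the indices in (13). Each exceptional index contributes at most $nQ^{1+o(1)}=\exp(O(L^{1/4}))$, so together they contribute $O(x)$.

Each vertex lies in two of the sets $V_j$. So the remaining indices contribute $\ll L\sqrt T\,\|\widetilde\Phi\|_2\|\widetilde\Phi'\|_2$. By (11),
$$\mathcal B_{\mathfrak m}\ll xQT^{1/2}L^{11}.$$
With §6.2 this proves (9), and hence Proposition 7. ∎

## References

[H] G. Harcos, *An additive problem in the Fourier coefficients of cusp forms*, Math. Ann. 326 (2003); arXiv:math/0101096.

[J] O. Järviniemi, *Equality of orders of a set of integers modulo a prime*, arXiv:1912.02554.

[JP] M. Just and P. Pollack, *Variations on a theme of Schinzel and Wójcik*, arXiv:2102.00370; published as *Comparing multiplicative orders mod p, as p varies*, New York J. Math. 27 (2021), 600–614.

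[KP] S. Konyagin and P. Pollack, *A problem in comparative order theory*, arXiv:2107.08998.

[L] B. Liu, *Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[O] OpenAI, *Primitive roots for every admissible integer base*; *The Poisson–Dirichlet law for prime predecessors*; *Weighted dilation graphs, smooth shifted primes and totient fibers*; preprints, 2026.

[S] P. Shiu, *A Brun–Titchmarsh theorem for multiplicative functions*, J. reine angew. Math. 313 (1980), 161–170.

[SW] A. Schinzel and J. Wójcik, *On a problem in elementary number theory*, Math. Proc. Cambridge Philos. Soc. 112 (1992), 225–232.

[T] J. A. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012), 389–434.
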